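\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Almost everywhere divergence of interpolation]
{Almost everywhere divergence of polynomial interpolation in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend two theorems of Erd\H{o}s and V\'ertesi to several variables. For
every choice of interpolation nodes in a compact subset of $\R^d$ of positive
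measure, or on a sphere, there is a continuous function whose Lagrange
interpolants diverge almost everywhere, and the Lebesgue function is at least of
order $\log n$ outside a set of small measure. Divergence persists for all
linear formulas that reproduce polynomials and use asymptotically the minimal
number of samples. On the sphere, and in the interior of a set in $\R^d$, any
fixed amount of oversampling can restore convergence.

The proofs combine a rank estimate for commutators with Grothendieck's
inequality. They also give a new and short argument in one variable.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $K\subseteq\R^D$ be compact, and let $d\geq1$ be the dimension of the
smallest real algebraic set that contains $K$. We assume that $K$ has positive
$d$-dimensional Hausdorff measure, and denote this measure, normalized to have
mass one on $K$, by $\mu$. The main examples are the compact subsets of $\R^d$
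of positive Lebesgue measure and the sphere $S^d\subseteq\R^{d+1}$. Let $\Pol_n$
be the space of restrictions to $K$ of real polynomials of total degree at most
$n$, and put $h(n)=\dim\Pol_n$.

A \emph{sampling formula of degree $n$} with $N$ nodes is an operator
\[
Lf(y)=\sum_{j=1}^N f(x_j)\,\ell_j(y),\qquad y\in K,
\]
with distinct nodes $x_j\in K$ and bounded measurable functions
$\ell_j:K\to\R$, such that $Lp=p$ for all $p\in\Pol_n$. Its \emph{Lebesgue
function} is
\[
\lambda_L(y)=\sum_{j=1}^N|\ell_j(y)|\geq1 .
\]
Necessarily $N\geq h(n)$. The case $N=h(n)$ is \emph{Lagrange interpolation}:
then $Lf$ is the unique element of $\Pol_n$ that agrees with $f$ at the nodes.

For $K=[-1,1]$ it is well understood that no choice of nodes makes Lagrange
interpolation converge. Faber \cite{Fa} proved that uniform convergence fails
for some continuous function, and Bernstein \cite{Be} that convergence fails at
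some point. For the Chebyshev nodes, Gr\"unwald \cite{Gr} and Marcinkiewicz
\cite{Ma} constructed continuous functions whose interpolants diverge
everywhere. Erd\H{o}s \cite{Er} showed that the Lebesgue functions of arbitrary
nodes tend to infinity in measure. The final results are due to Erd\H{o}s and
V\'ertesi \cite{EV1,EV2}. For arbitrary operators $L_n$ of Lagrange
interpolation of degree $n$ on $[-1,1]$,
\begin{align}
&\mu\{\lambda_{L_n}\leq\eta(\eps)\log n\}<\eps
\quad\text{for every $\eps>0$, with some $\eta(\eps)>0$,}\label{eq_ev1}\\
&\limsup_{n\to\infty}|L_nf|=\infty
\quad\text{almost everywhere, for some continuous $f$.}\label{eq_ev2}
\end{align}
See \cite{SzV} for an account of this theory.

In several variables, Faber's theorem has counterparts on the sphere \cite{Da},
the ball \cite{Su} and the torus \cite{SV}. These are lower bounds for the norm
of an arbitrary projection. They are obtained by averaging over a group of
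symmetries, and do not locate the points where interpolation fails. The proofs
of \eqref{eq_ev1} and \eqref{eq_ev2}, on the other hand, use the ordering of the
nodes and the product formula for $\ell_j$. Neither is available for $d\geq2$,
and restriction to a line does not help, because the line need not contain any
nodes. To our knowledge, the validity of \eqref{eq_ev1} and \eqref{eq_ev2} for
arbitrary nodes has remained open for $d\geq2$, even on the square.

We prove both statements in every dimension. The first one holds in a form that
allows for additional nodes.

\begin{theorem}\label{th_leb}
For every $\eps\in(0,1)$ there is $\eta=\eta(K,\eps)>0$ with the following
property. If $L$ is a sampling formula of degree $n\geq1$ with
$N\leq(1+\theta)h(n)$ nodes, where $1/n\leq\theta\leq1$, then
\[
\mu\{y\in K:\lambda_L(y)\leq\eta\log(1/\theta)\}<\eps .
\]
In particular, \eqref{eq_ev1} holds for Lagrange interpolation at arbitrary
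nodes in $K$.
\end{theorem}

Theorem \ref{th_leb} concerns the worst function for each point separately. Our
main result provides one function that is bad at almost all points.

\begin{theorem}\label{th_div}
Let $L_n$ be sampling formulas of degree $n$ with $N_n$ nodes, defined for
infinitely many $n$, and assume that $\liminf_n N_n/h(n)=1$. Then
\[
\limsup_{n\to\infty}|L_nf(y)|=\infty\qquad\text{for $\mu$-almost every }y\in K,
\]
for all $f$ in a dense $G_\delta$ subset of $C(K)$. In particular,
\eqref{eq_ev2} holds for Lagrange interpolation at arbitrary nodes in $K$.
\end{theorem}

The theorem can be read as a strict density inequality.

\begin{cor}\label{cor_strict}
If, for every $f\in C(K)$, the sequence $L_nf$ converges on some set of positive
measure, then $\liminf_n N_n/h(n)>1$.
\end{cor}

Necessary density conditions for polynomial sampling are usually derived from
norm inequalities on all of $K$, as in \cite{Mz,BO}. Corollary \ref{cor_strict}
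assumes only pointwise convergence, on a set that may depend on the function.
Its threshold cannot be raised.

\begin{theorem}\label{th_sharp}
Let $K$ be the sphere $S^d$ or a compact subset of $\R^d$ with non-empty
interior, and let $\sigma>0$. There are sampling formulas $L_n$ with
$N_n/h(n)\to(1+\sigma)^d$ such that, for every $f\in C(K)$, $L_nf\to f$ locally
uniformly in the interior of $K$ (uniformly, in the case of the sphere).
\end{theorem}

Theorem \ref{th_sharp} is included for comparison. Its proof is a routine use of
the technique of \cite{LO,GHOR}, in which the Lagrange functions of Fekete
points are multiplied by a localized kernel.

The proofs of Theorems \ref{th_leb} and \ref{th_div} have three ingredients.

(i) \emph{Commutators of low rank.} The commutator of $L$ with a polynomial of
degree $m$ annihilates $\Pol_{n-m}$. If there are few nodes, its rank is
therefore $O(mn^{d-1})$. This is the phenomenon behind the Christoffel--Darboux
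formula, and it replaces the product formula for $\ell_j$.

(ii) \emph{A lower bound at every scale.} Near the diagonal, such a commutator
cannot be too small. By Grothendieck's inequality, this is compatible with low
rank only if its norm from $\ell^\infty$ to $L^1$ is bounded below
(Proposition \ref{prop_scale}). As a result, the nodes at distance about $1/m$
from a typical point contribute a fixed amount, for each of many scales $m$.

(iii) \emph{Adding up the scales.} We combine $\kappa$ scales with random signs
and gain a factor $\sqrt\kappa$. This produces large values on a set whose
measure is small, but independent of $n$. The set is then enlarged by using
several degrees, a device that goes back to \cite{Gr,Ma}.

The order $\log n$ in Theorem \ref{th_leb} is optimal for $d=1$. For $d=2$ it
cannot be replaced by a power of $n$, since the Padua points on the square have
Lebesgue constant $O(\log^2n)$ \cite{Padua}. We do not know whether it can be
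improved to $\log^dn$.

Section \ref{sec_prel} contains the notation and the auxiliary results. The
estimate for a single scale and Theorem \ref{th_leb} are proved in Section
\ref{sec_scale}, Theorem \ref{th_div} in Section \ref{sec_div}, and Theorem
\ref{th_sharp} in Section \ref{sec_sharp}. Two lemmas on general operators on
$\ell^\infty$, in which polynomials play no role, are proved in Section
\ref{sec_ops}.

\section{Preliminaries}\label{sec_prel}

\subsection{Notation}
After a dilation we may assume that $K$ has diameter at most $1$. Constants
$C,c>0$ depend only on $K$, while $C_\eps,c_\eps>0$ may also depend on $\eps$.
They can change from line to line. The $i$-th coordinate of $z\in\R^D$ is
$z^{(i)}$, and $\E$ denotes the average over independent random signs $\pm$.

We will need to leave the data at certain nodes untouched. Given a formula $L$
and a finite set $Z\subseteq K$, we put
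\[
J=\{j:x_j\notin Z\},\qquad
Lg=\sum_{j\in J}g_j\ell_j\quad\text{for }g\in\ell^\infty(J).
\]
For a function $P$ on $K$, we write $Pg$ for the sequence $(P(x_j)g_j)_{j\in J}$.

Only two properties of $K$ are used in Sections \ref{sec_scale} and
\ref{sec_div}:
\begin{gather}
h(n)\leq Cn^d,\qquad h(n)-h(n-k)\leq Ckn^{d-1}\qquad(1\leq k\leq n),
\label{eq_dim}\\
\mu(B(x,r))\leq Cr^d\qquad(x\in\R^D,\ r>0).\label{eq_vol}
\end{gather}
The first holds because the Hilbert function $h$ agrees with a polynomial of
degree $d$ for large $n$ \cite[Chapter 9]{CLO}. The second is the standard
volume bound for a real algebraic set of dimension $d$ \cite[Chapter 5]{YC}.
Both are elementary in $\R^d$ and on the sphere.

\subsection{Peak polynomials}
Fix $A=2D+4$. For odd $m\geq1$, the function
$\tau_m(t)=\sin(m\arcsin t)/(mt)$ is an even polynomial of degree $m-1$, with
$\tau_m(0)=1$. On $[-1,1]$ it satisfies $|\tau_m(t)|\leq\min\{1,1/(m|t|)\}$, and
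$\tau_m(t)\geq2/\pi$ for $m|t|\leq1$. Hence
\[
q_m(z)=\tau_m(|z|)^A
\]
is a polynomial on $\R^D$ of degree at most $A(m-1)$, with $q_m(0)=1$ and
\begin{equation}\label{eq_q}
0\leq q_m(z)\leq2^A(1+m|z|)^{-A}\quad\text{if }|z|\leq1,\qquad
q_m(z)\geq2^{-A}\quad\text{if }m|z|\leq1 .
\end{equation}
Let $m_1$ be odd and $m_k=3^{k-1}m_1$. Since $A\geq D+3$ and
$\sum_km_kt(1+m_kt)^{-2}$ is bounded for $t\geq0$, we get
\begin{equation}\label{eq_sum}
\sum_{k\geq1}m_k|z|\,q_{m_k}(z)\leq C(1+m_1|z|)^{-D-1},\qquad|z|\leq1 .
\end{equation}

\subsection{Two lemmas on operators}
In the following statements, $J$ is a finite set and $(\Omega,\mu)$ is a measure
space with $\mu(\Omega)\leq1$. The proofs are in Section \ref{sec_ops}.

\begin{lemma}\label{lem_rank}
Let $Bg=\sum_{j\in J}g_jb_j$, with $b_j\in L^1(\Omega)$, and let
$E_j\subseteq\Omega$, $j\in J$, be disjoint measurable sets. Then
\[
\bigg[\sum_{j\in J}\Big(\int_{E_j}|b_j|\,d\mu\Big)^{1/2}\bigg]^2
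\leq2\rank(B)\,\norm{B}_{\ell^\infty(J)\to L^1(\Omega)} .
\]
\end{lemma}

\begin{lemma}\label{lem_fact}
Let $T:\ell^\infty(J)\to L^\infty(\Omega)$ be linear, $M>0$ and $0<\gamma<1$.
Assume that $\mu\{|Tg|>M\}\leq\gamma/6$ whenever $\norm{g}_\infty\leq1$. Then
there is $\Omega'\subseteq\Omega$ with $\mu(\Omega\setminus\Omega')\leq\gamma$
and
\[
\norm{Tg}_{L^2(\Omega')}\leq C\gamma^{-3/2}M\norm{g}_\infty,
\qquad g\in\ell^\infty(J),
\]
where $C$ is an absolute constant.
\end{lemma}

\section{A lower bound at every scale}\label{sec_scale}

\subsection{A dominant node}
We first attach to most points $y$ a node whose coefficient $\ell_j(y)$ is large
in relation to its distance from $y$.

\begin{lemma}\label{lem_node}
Let $\eps\in(0,1)$ and let $Z\subseteq K$ be finite. There are
$c_1=c_1(K,\eps)\in(0,1)$ and $n_1=n_1(K,\eps,Z)$ such that the following holds
for every formula of degree $n\geq n_1$ with $N\leq2h(n)$ nodes. There are a set
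$G\subseteq K$ with $\mu(G)\geq1-\eps/2$ and a measurable map $j:G\to J$ such
that, for $y\in G$,
\begin{equation}\label{eq_node}
n|y-x_{j(y)}|\geq c_1,\qquad
|\ell_{j(y)}(y)|\geq c_1\big(1+n|y-x_{j(y)}|\big)^{d+2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $t_j(y)=1+n|y-x_j|$. By \eqref{eq_dim} and \eqref{eq_vol},
\[
\mu\Big\{\min_jn|y-x_j|<r\Big\}\leq Cr^d,\qquad
\int_K\sum_{j=1}^Nt_j^{-d-1}\,d\mu\leq CNn^{-d}\leq C .
\]
Choose $\rho=\rho(K,\eps,Z)>0$ so that the $\rho$-neighborhood of $Z$ has
measure at most $\eps/6$. We discard this neighborhood and two more sets of
measure at most $\eps/6$. On the remaining set $G$ we have
\begin{equation}\label{eq_G}
\operatorname{dist}(y,Z)\geq\rho,\qquad\min_jn|y-x_j|\geq c_\eps,\qquad
\sum_{j=1}^Nt_j(y)^{-d-1}\leq C_\eps .
\end{equation}

Fix $y\in G$, and let $R(x)=\prod_{z\in Z}|x-z|^2/|y-z|^2$. Then $R(y)=1$, $R$
vanishes on $Z$, and for $x\in K$
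\[
0\leq R(x)\leq(1+|x-y|/\rho)^{2\#Z}\leq1+n|x-y|,
\]
provided that $n$ is large in terms of $\rho$ and $\#Z$. Let $\nu$ be the
largest odd integer not exceeding $n/(2A)$. For large $n$ we have
$\nu\geq n/(4A)$, and $x\mapsto q_\nu(y-x)R(x)$ belongs to $\Pol_n$. The formula
reproduces this polynomial at $y$. Thus, by \eqref{eq_q},
\[
1=\sum_{j\in J}\ell_j(y)\,q_\nu(y-x_j)R(x_j)
\leq C\sum_{j\in J}|\ell_j(y)|\,t_j(y)^{1-A}.
\]
In view of \eqref{eq_G}, some $j\in J$ satisfies
$|\ell_j(y)|\geq c_\eps t_j(y)^{A-d-2}\geq c_\eps t_j(y)^{d+2}$. We let $j(y)$
be the first such index.
\end{proof}

\subsection{The commutators}
Let $E\subseteq K$ be measurable. Given an odd integer $m$, an index $i\leq D$,
and a measurable map $a:E\to K$, define $B_m:\ell^\infty(J)\to L^1(E)$ by
\begin{equation}\label{eq_B}
B_mg(y)=\sum_{j\in J}g_j\,\ell_j(y)\;m\,(y-x_j)^{(i)}\,q_m(a(y)-x_j).
\end{equation}
The map $a$ will be the identity in the proof of Theorem \ref{th_leb}, and
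piecewise constant in the proof of Theorem \ref{th_div}.

\begin{prop}\label{prop_scale}
Let $\eps\in(0,1)$. There are $\theta_1,c_2>0$, depending only on $K$ and
$\eps$, with the following property. Let $Z\subseteq K$ be finite,
$0<\theta\leq\theta_1$, and let $L$ be a formula of degree
$n\geq n_1(K,\eps,Z)$ with $N\leq(1+\theta)h(n)$ nodes. Assume that
$\mu(E)\geq\eps$ and that
\begin{equation}\label{eq_small}
|\ell_j(y)|\leq1/\theta,\qquad y\in E,\ j\in J.
\end{equation}
Then there is an index $i$ such that
\[
\norm{B_m}_{\ell^\infty(J)\to L^1(E)}\geq c_2
\]
for every odd $m\in[\theta n,\sqrt\theta\,n]$ and every map $a$ with
$|a(y)-y|\leq1/(2m)$ on $E$.
\end{prop}

\begin{proof}
{\em Step 1 (The rank).}
For fixed $y$, the polynomial $P_y(x)=m(y-x)^{(i)}q_m(a(y)-x)$ has degree at
most $Am$, and $P_y(y)=0$. We take $\theta_1\leq A^{-2}$, so that $Am\leq n$. If
$p\in\Pol_{n-Am}$, then
\[
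\sum_{j=1}^Np(x_j)\ell_j(y)P_y(x_j)=L(P_yp)(y)=P_y(y)p(y)=0 .
\]
An element of $\Pol_n$ is determined by its values at the nodes. Therefore the
operator \eqref{eq_B}, with the sum extended over all $N$ nodes, has a kernel of
dimension at least $h(n-Am)$. Omitting nodes does not increase the rank. By
\eqref{eq_dim} and $m\geq\theta n$,
\begin{equation}\label{eq_rank}
\rank(B_m)\leq N-h(n-Am)\leq\theta h(n)+Cmn^{d-1}\leq Cmn^{d-1}.
\end{equation}

{\em Step 2 (Choice of the sets).}
Let $G$ and $j(y)$ be as in Lemma \ref{lem_node}, and put
$t(y)=1+n|y-x_{j(y)}|$. For $s\geq0$ and $i\leq D$, let $F_{s,i}$ be the set of
$y\in E\cap G$ such that
\[
2^s\leq t(y)<2^{s+1},\qquad|(y-x_{j(y)})^{(i)}|\geq D^{-1/2}|y-x_{j(y)}| .
\]
These sets cover $E\cap G$, which has measure at least $\eps/2$. We can thus fix
$s$ and $i$ such that $F=F_{s,i}$ satisfies $\mu(F)\geq c_\eps2^{-s}$. The sets
$E_j=\{y\in F:j(y)=j\}$ partition $F$. Since $E_j\subseteq B(x_j,2^{s+1}/n)$,
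\begin{equation}\label{eq_Ej}
\mu(E_j)\leq C2^{sd}n^{-d}.
\end{equation}

{\em Step 3 (The size near the diagonal).}
By \eqref{eq_node} and \eqref{eq_small},
$t(y)\leq(c_1\theta)^{-1/(d+2)}\leq(c_1\theta)^{-1/3}$ on $F$. If $\theta_1$ is
small enough, then for $y\in E_j$
\[
m|a(y)-x_j|\leq\tfrac12+\sqrt\theta\,t(y)
\leq\tfrac12+c_1^{-1/3}\theta^{1/6}\leq1 .
\]
Hence $q_m(a(y)-x_j)\geq2^{-A}$. Using \eqref{eq_node} again, we see that the
kernel $b_j(y)=\ell_j(y)P_y(x_j)$ of $B_m$ satisfies
\[
|b_j(y)|\geq c_\eps\,2^{s(d+2)}\,\frac mn,\qquad y\in E_j .
\]
Moreover, \eqref{eq_Ej} gives
$\sum_j\mu(E_j)^{1/2}\geq c\,\mu(F)\,2^{-sd/2}n^{d/2}$. Consequently,
\[
\bigg[\sum_{j\in J}\Big(\int_{E_j}|b_j|\,d\mu\Big)^{1/2}\bigg]^2
\geq c_\eps\,2^{s(d+2)}\,\frac mn\cdot2^{-2s}\,2^{-sd}n^d
=c_\eps\,mn^{d-1}.
\]
The claim follows from Lemma \ref{lem_rank} and \eqref{eq_rank}.
\end{proof}

\subsection{Proof of Theorem \ref{th_leb}}
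Take $Z=\emptyset$, and decrease $\theta_1$ so that
$\theta_1\leq\min\{1/81,1/n_1\}$. We require that $\eta\leq1$ and
$\eta\log(1/\theta_1)<1$. Let
\[
E=\{\lambda_L\leq\eta\log(1/\theta)\}.
\]
If $\theta>\theta_1$, this set is empty, because $\lambda_L\geq1$.

Suppose that $\theta\leq\theta_1$ and $\mu(E)\geq\eps$. Then
$n\geq1/\theta\geq n_1$, and \eqref{eq_small} holds. Let $m_1$ be the smallest
odd integer with $m_1\geq\theta n$. As $\theta n\geq1$, we have
$m_1\leq3\theta n$. Thus $m_k=3^{k-1}m_1$ lies in $[\theta n,\sqrt\theta\,n]$
for
\[
1\leq k\leq\kappa:=\lfloor\tfrac12\log_3(1/\theta)\rfloor,
\]
and $\kappa\geq\frac14\log_3(1/\theta)$. We apply Proposition \ref{prop_scale}
with $a(y)=y$. By \eqref{eq_sum},
\[
c_2\kappa\leq\sum_{k=1}^\kappa\norm{B_{m_k}}
\leq\int_E\sum_{j=1}^N|\ell_j(y)|\sum_{k=1}^\kappa
m_k|y-x_j|\,q_{m_k}(y-x_j)\,d\mu(y)
\leq C\eta\log(1/\theta).
\]
This is impossible if $\eta$ is small in terms of $K$ and $\eps$. \qed

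\section{Almost everywhere divergence}\label{sec_div}

\subsection{Large values for a single degree}
The essential point in the next statement is that $\delta$ depends neither on
$n$ nor on $Z$.

\begin{prop}\label{prop_one}
Let $M\geq1$ and $\eps\in(0,1)$. There are $\delta,\theta>0$, depending only on
$K$, $M$ and $\eps$, with the following property. For every finite
$Z\subseteq K$ there is $n_2$ such that, if $L$ is a formula of degree
$n\geq n_2$ with $N\leq(1+\theta)h(n)$ nodes and $\mu(E)\geq\eps$, then
\[
\mu\{y\in E:|Lg(y)|>M\}>\delta
\]
for some $g\in\ell^\infty(J)$ with $\norm{g}_\infty\leq1$.
\end{prop}

\begin{proof}
Let $\theta_1$, $c_2$ and $n_1$ be the constants of Proposition \ref{prop_scale}
for $\eps/2$. Let $\kappa$ be a large integer, depending on $K$, $M$ and $\eps$,
to be chosen at the end. Put
\[
\theta=\min\{\theta_1,1/M,9^{-\kappa}\},\qquad n_2=\max\{n_1,1/\theta\}.
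\]
The number $\delta\leq\eps/24$ will be chosen in Step 2. Assume, to the
contrary, that
\begin{equation}\label{eq_hyp}
\mu\{y\in E:|Lg(y)|>M\}\leq\delta\qquad\text{whenever }\norm{g}_\infty\leq1 .
\end{equation}

{\em Step 1 (Passing to a subset).}
If $|\ell_j(y)|>M$ for some $j\in J$, then $|\sum_{k\in J}\pm\ell_k(y)|>M$ with
probability at least $1/2$. By \eqref{eq_hyp} and Fubini's theorem, the points
$y\in E$ with this property form a set of measure at most $2\delta$. We remove
this set, as well as the exceptional set of Lemma \ref{lem_fact} with
$\gamma=\eps/4$. What remains is a set $E'$ with $\mu(E')\geq\eps/2$, on which
\eqref{eq_small} holds, and such that
$\norm{Lg}_{L^2(E')}\leq C_\eps M\norm{g}_\infty$. By \eqref{eq_hyp} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq_U}
\int_U|Lg|\,d\mu\leq M\big(\mu(U)+C_\eps\sqrt\delta\,\big)\norm{g}_\infty
\qquad\text{for all measurable }U\subseteq E'.
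\end{equation}

{\em Step 2 (Data that depend on the location).}
Let $m_1$ be the smallest odd integer with $m_1\geq\theta n$, and let
$m_k=3^{k-1}m_1$. As before, $m_1,\dots,m_\kappa\in[\theta n,\sqrt\theta\,n]$.
Tile $\R^D$ by a grid of half-open cubes of diameter $1/(2m_\kappa)$. We consider
only the cubes $Q$ that meet $K$, and choose a point $a_Q\in Q\cap K$ in each of
them. We claim that, if $\delta$ is small enough, then
\begin{equation}\label{eq_loc}
\sum_Q\int_{Q\cap E'}|Lf_Q|\,d\mu\leq CM
\end{equation}
for every family of sequences $f_Q\in\ell^\infty(J)$ such that
\begin{equation}\label{eq_decay}
|f_Q(j)|\leq(1+m_1|x_j-a_Q|)^{-D-1},\qquad j\in J .
\end{equation}

To see this, let $S=\lceil2\sqrt D\,3^{\kappa-1}\rceil+1$, and divide the cubes
into $S^D$ classes according to their position in the grid modulo $S$. Within a
class $\mathcal C$, the points $a_Q$ are $1/m_1$-separated. By \eqref{eq_decay},
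the sum $g=\sum_{Q\in\mathcal C}\pm f_Q$ satisfies $\norm{g}_\infty\leq C$ for
every choice of signs. In addition, $|Lf_Q(y)|\leq\E|Lg(y)|$ for every
$Q\in\mathcal C$ and every $y$. With
$U_{\mathcal C}=E'\cap\bigcup_{Q\in\mathcal C}Q$, estimate \eqref{eq_U} gives
\[
\sum_{Q\in\mathcal C}\int_{Q\cap E'}|Lf_Q|\,d\mu
\leq\E\int_{U_{\mathcal C}}|Lg|\,d\mu
\leq CM\big(\mu(U_{\mathcal C})+C_\eps\sqrt\delta\,\big).
\]
We choose $\delta$ so that $S^DC_\eps\sqrt\delta\leq1$. This choice depends only
on $K$, $\eps$ and $\kappa$. The sets $U_{\mathcal C}$ are disjoint, so
\eqref{eq_loc} follows by summing over the classes.

{\em Step 3 (Adding up the scales).}
Put $a(y)=a_Q$ for $y\in Q$. Proposition \ref{prop_scale}, applied to $E'$,
yields an index $i$ and sequences $g_k$ with $\norm{g_k}_\infty\leq1$ and
\begin{equation}\label{eq_lower}
\int_{E'}|B_{m_k}g_k|\,d\mu\geq c_2,\qquad1\leq k\leq\kappa .
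\end{equation}
Define
\[
u_{k,Q}=q_{m_k}(a_Q-\cdot)\,g_k,\qquad v_{k,Q}=m_k\,(a_Q-\cdot)^{(i)}\,u_{k,Q}.
\]
Writing $y-x_j=(a_Q-x_j)+(y-a_Q)$ in \eqref{eq_B}, we find
\begin{equation}\label{eq_split}
B_{m_k}g_k(y)=Lv_{k,Q}(y)+m_k(y-a_Q)^{(i)}\,Lu_{k,Q}(y),\qquad y\in Q\cap E'.
\end{equation}

For each $k$, the family $2^{-A}u_{k,Q}$ satisfies \eqref{eq_decay}, by
\eqref{eq_q}. Also, $m_k|y-a_Q|\leq3^{k-\kappa}$ on $Q$. By \eqref{eq_loc}, the
last terms in \eqref{eq_split}, integrated over $E'$ and summed over $k$,
contribute at most $CM$.

By \eqref{eq_sum}, the family $\sum_{k=1}^\kappa\pm v_{k,Q}$ satisfies
\eqref{eq_decay} up to a constant that depends neither on the signs nor on
$\kappa$. The inequalities of Cauchy--Schwarz and Khintchine, followed by
\eqref{eq_loc}, give
\[
\sum_Q\int_{Q\cap E'}\sum_{k=1}^\kappa|Lv_{k,Q}|\,d\mu
\leq C\sqrt\kappa\;\E\sum_Q\int_{Q\cap E'}
\Big|L\Big(\sum_{k=1}^\kappa\pm v_{k,Q}\Big)\Big|\,d\mu
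\leq C\sqrt\kappa\,M .
\]
Together with \eqref{eq_lower}, this shows that $c_2\kappa\leq C\sqrt\kappa\,M$,
where $C$ depends only on $K$. Choosing $\kappa>(CM/c_2)^2$, we reach a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th_div}}
After passing to a subsequence, we may assume that $N_n/h(n)\to1$.

{\em Step 1 (Exhaustion).}
We show that, for all $M\geq1$, $\eps\in(0,1)$ and $n_*$, there is $f\in C(K)$
with
\begin{equation}\label{eq_exh}
\norm{f}_\infty\leq1,\qquad\mu\Big\{\sup_{n\geq n_*}|L_nf|\leq M\Big\}<\eps .
\end{equation}
Let $\delta$ and $\theta$ be as in Proposition \ref{prop_one}. Suppose that we
have selected a finite set $I$ of degrees $n\geq n_*$, and have defined $f$, with
$|f|\leq1$, on the set $Z$ of all nodes of the formulas $L_n$, $n\in I$. Let
\[
E=\{y\in K:|L_nf(y)|\leq M\text{ for all }n\in I\}.
\]
We start with $I=Z=\emptyset$ and $E=K$.

If $\mu(E)\geq\eps$, we select a new degree $n\geq n_*$ so large that
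Proposition \ref{prop_one} applies to $L_n$, $Z$ and $E$. Let $g$ be the
sequence it provides. Extend $f$ in two ways, by putting $f_\pm(x_j)=\pm g_j$ at
the nodes $x_j\notin Z$ of $L_n$. Then $L_nf_+-L_nf_-=2L_ng$. Hence, wherever
$|L_ng|>M$, at least one of $|L_nf_+|$ and $|L_nf_-|$ exceeds $M$. For one of
the two extensions, this happens on a subset of $E$ of measure greater than
$\delta/2$. We keep that extension and add $n$ to $I$.

The values on $Z$ have not changed, so $\mu(E)$ has decreased by more than
$\delta/2$. After at most $2/\delta$ steps we have $\mu(E)<\eps$. Any continuous
extension of $f$ to $K$ with $\norm{f}_\infty\leq1$ now satisfies
\eqref{eq_exh}.

{\em Step 2 (Baire's theorem).}
For $M\geq1$ and $\eps\in(0,1)$, consider
\[
\mathcal U_{M,\eps}
=\Big\{f\in C(K):\mu\big\{\sup\nolimits_n|L_nf|\leq M\big\}<\eps\Big\}.
\]
If $f\in\mathcal U_{M,\eps}$, then $\mu\{\max_{n\in I}|L_nf|\leq M'\}<\eps$ for
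some finite set $I$ and some $M'>M$. Since each $\lambda_{L_n}$ is bounded, it
follows that $\mathcal U_{M,\eps}$ is open.

Let $p$ be a polynomial and $0<r<1$. Take $f$ as in \eqref{eq_exh}, with
$n_*=\deg p$ and with $(M+\norm{p}_\infty)/r$ in place of $M$. For $n\geq n_*$
we have $L_n(p+rf)=p+rL_nf$, and therefore $p+rf\in\mathcal U_{M,\eps}$. By the
Weierstrass theorem, $\mathcal U_{M,\eps}$ is dense.

Thus $\bigcap_{k\geq2}\mathcal U_{k,1/k}$ is a dense $G_\delta$ set. Each of its
elements satisfies $\sup_n|L_nf|=\infty$ almost everywhere. As every $L_nf$ is
finite, the upper limit is infinite as well. \qed

\section{Convergent formulas close to the critical density}\label{sec_sharp}

\begin{proof}[Proof of Theorem \ref{th_sharp}]
Let $n$ be large and $n'=\lfloor(1+\sigma)n\rfloor$. Choose $N=h(n')$ Fekete
points for $\Pol_{n'}$, that is, points $x_j\in K$ that maximize the modulus of
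the Vandermonde determinant. By Cramer's rule, their Lagrange polynomials $p_j$
satisfy $|p_j|\leq1$ on $K$. Clearly $N/h(n)\to(1+\sigma)^d$.

Let $\nu$ be the largest odd integer not exceeding $\sigma n/A$, and set
\[
\ell_j(y)=p_j(y)\,q_\nu(y-x_j).
\]
For $p\in\Pol_n$ and $y\in K$, the function $x\mapsto p(x)q_\nu(y-x)$ belongs to
$\Pol_{n'}$. Interpolating it and evaluating at $x=y$, we obtain
$\sum_jp(x_j)\ell_j(y)=p(y)$. So the $\ell_j$ define a sampling formula $L_n$ of
degree $n$.

Let $K''$ be a compact subset of the interior of $K$, and let $K'$ be a compact
neighborhood of $K''$ in that interior. On the sphere we take $K'=K''=K$.
Bernstein's inequality bounds the gradients of the $p_j$ by $O(n)$ near $K'$.
Since $p_j(x_k)=\delta_{jk}$, the nodes in $K'$ are separated by a constant
multiple of $1/n$. By \eqref{eq_q}, for $y\in K''$,
\[
\lambda_{L_n}(y)\leq2^A\sum_{x_j\in K'}(1+\nu|y-x_j|)^{-A}+O(N\nu^{-A})=O(1),
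\]
uniformly in $n$ and $y$. Finally,
$|L_nf-f|\leq(1+\lambda_{L_n})\inf_{p\in\Pol_n}\norm{f-p}_\infty$, which tends
to zero uniformly on $K''$.
\end{proof}

\section{Operators on $\ell^\infty$}\label{sec_ops}

We use Grothendieck's inequality in its factorization form; see
\cite[Section 2]{Pi}. Let $(a_{kj})$ be a finite real matrix with
$|\sum a_{kj}s_kt_j|\leq\beta$ whenever $|s_k|,|t_j|\leq1$. Then there are
probability vectors $u,v$ such that
\begin{equation}\label{eq_GT}
\Big|\sum_{k,j}a_{kj}s_kt_j\Big|
\leq2\beta\Big(\sum_ku_ks_k^2\Big)^{1/2}\Big(\sum_jv_jt_j^2\Big)^{1/2}
\end{equation}
for all real $s,t$. The real Grothendieck constant is less than $2$, so we may,
and do, assume that all $u_k$ and $v_j$ are positive.

\subsection{Proof of Lemma \ref{lem_rank}}
The lemma is a variant of the familiar principle that a matrix with a dominant
diagonal has large rank; compare \cite{Al}. Let $r$ and $\beta$ be the rank and
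the norm of $B$, and put
\[
a_{kj}=\int_{E_k}\sign(b_k)\,b_j\,d\mu,\qquad k,j\in J .
\]
This matrix has rank at most $r$, and $a_{jj}=\int_{E_j}|b_j|\,d\mu$. Since the
sets $E_k$ are disjoint, it satisfies the hypothesis of \eqref{eq_GT}. Hence the
matrix $\tilde a_{kj}=a_{kj}/\sqrt{u_kv_j}$ has norm at most $2\beta$ on
$\ell^2(J)$. It has at most $r$ non-zero eigenvalues, so
$\sum_j\tilde a_{jj}\leq2r\beta$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_j\sqrt{a_{jj}}\Big)^2
\leq\Big(\sum_j\tilde a_{jj}\Big)\Big(\sum_j\sqrt{u_jv_j}\Big)\leq2r\beta .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem_fact}}
This is a quantitative form of the factorization theorems of Nikishin \cite{Ni}
and Maurey \cite{Mau}, and the proof follows their ideas.

Approximate the images of the unit vectors under $T$ by simple functions, with
uniform error at most $M/\#J$. This changes $Tg$ by at most $M\norm{g}_\infty$.
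After doubling $M$, we may therefore assume that $\Omega$ is a finite set whose
points have positive measure. We normalize so that $M=1$. Throughout the proof,
$\norm{g}_\infty\leq1$.

{\em Step 1 (A weak type estimate).}
Choose a maximal family of disjoint non-empty sets $W_k\subseteq\Omega$ for
which there are $g_k$ with $\norm{g_k}_\infty\leq1$ and $|Tg_k|>1/\mu(W_k)$ on
$W_k$. The random sum $g=\sum_k\pm\mu(W_k)g_k$ has norm at most $1$. At each
point of $\bigcup_kW_k$, we have $|Tg|>1$ with probability at least $1/2$. By
the hypothesis, $\mu(\bigcup_kW_k)\leq\gamma/3$. On the complement $\Omega_0$,
maximality implies
\begin{equation}\label{eq_weak}
\mu\{\omega\in\Omega_0:|Tg(\omega)|>t\}\leq1/t,\qquad t>0,
\end{equation}
since otherwise this level set could be added to the family.

{\em Step 2 (From $L^1$ to $L^2$).}
Let $F\subseteq\Omega_0$ and $\beta(F)=\norm{T}_{\ell^\infty(J)\to L^1(F)}$.
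Apply \eqref{eq_GT} to the matrix of $g\mapsto(\mu(\omega)Tg(\omega))_{\omega\in F}$.
We obtain a probability vector $u$ on $F$ such that
\[
\sum_{\omega\in F}\frac{\mu(\omega)^2|Tg(\omega)|^2}{u_\omega}\leq4\beta(F)^2 .
\]
For $R>0$, the set $F_R=\{\omega\in F:u_\omega\leq R\mu(\omega)\}$ then satisfies
\begin{equation}\label{eq_FR}
\mu(F\setminus F_R)\leq1/R,\qquad\norm{Tg}_{L^2(F_R)}\leq2\sqrt R\,\beta(F).
\end{equation}

{\em Step 3 (Iteration).}
By \eqref{eq_weak}, \eqref{eq_FR} and the Cauchy--Schwarz inequality,
\[
\beta(F_R)\leq t+2\beta(F)\sqrt{R/t},\qquad t>0 .
\]
With $t=\beta(F)/4$ and $R=\beta(F)/256$, this reads
$\beta(F_R)\leq\beta(F)/2$. Thus $\beta$ can be halved by removing a set of
measure at most $256/\beta$. We start with $F=\Omega_0$ and repeat this
operation as long as $\beta>\beta_0:=1536/\gamma$. The process stops after
finitely many steps, and removes a set of measure at most
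$512/\beta_0=\gamma/3$. A last application of \eqref{eq_FR}, with $R=3/\gamma$,
gives a set $\Omega'$ such that $\mu(\Omega\setminus\Omega')\leq\gamma$ and
$\norm{Tg}_{L^2(\Omega')}\leq2\sqrt{3/\gamma}\,\beta_0$. \qed

\end{document}
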